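# The Intersection Homology $D$-Module under Reduction to Finite Characteristic

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X=\operatorname{Spec}R$ be a smooth affine variety over an algebraically closed field $k$, and let $Y\subseteq X$ be an irreducible subvariety of codimension $c$ with ideal $I$. The local cohomology module $H^c_I(R)$ contains exactly one simple $D_R$-submodule, the intersection homology module $\mathcal L(Y,X)$. In characteristic zero this is due to Brylinski and Kashiwara [BK]. In characteristic $p$ it is due to Blickle [Bl], who builds the module from the parameter test module. The two constructions use different methods, and [Bl, §6.2] asks how their results are related.

**Question 1.1.** *Let $k$ have characteristic zero. Does $\mathcal L(Y,X)$ reduce to its characteristic $p$ counterpart at infinitely many primes? More generally, what does reduction do to a simple $D$-module?*

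There are two reasons for doubt. In characteristic $p$ the ring $D_R$ contains all divided powers of derivations and is not noetherian, so the usual spreading-out arguments do not apply. Also, the structure of $H^c_I(R)$ depends on the prime. For the cone over a smooth plane cubic it has length three in characteristic zero, two at an ordinary prime, and one at a supersingular prime.

We show that the answer is yes in all but finitely many characteristics, with no ordinarity hypothesis. This is a special case of a theorem on all simple modules of geometric origin.

From now on $k$ has characteristic zero. For a commutative ring $K$ put $R_K=K[x_1,\dots,x_n]$. Let $A_K=R_K\langle\partial_1,\dots,\partial_n\rangle$ be the Weyl algebra, and let $D_K$ be the full ring of $K$-linear differential operators on $R_K$. It has the basis $x^a\partial^{[b]}$, where $\partial^{[b]}=\partial^b/b!$. The two rings agree if $K\supseteq\mathbb Q$.

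A simple $D_k$-module $M$ is *of geometric origin* if it is the minimal extension of an irreducible constituent of the Gauss–Manin connection of a smooth projective family $Z\to U$. Here $U\subseteq\mathbb A^n_k$ is smooth, irreducible and locally closed. The case $Z=U$ gives $\mathcal L(\overline U,\mathbb A^n)$.

Fix $0\ne m\in M$. For a large enough finitely generated subring $T\subseteq k$, the module $M_T=A_Tm$ is $T$-free and $M_T\otimes_Tk=M$. A *Witt point* of $T$ is a ring map $s:T\to V=W(\kappa)$, where $\kappa$ is a perfect field of characteristic $p$. We may take $T$ smooth over $\mathbb Z$, and then every closed point lifts to a Witt point. Put
$$M_s=M_T\otimes_TV,\qquad \Lambda_s(M)=D_V\,m\subseteq M_s[1/p],\qquad \overline M_s=\Lambda_s(M)/p\Lambda_s(M).$$
The $D_\kappa$-module $\overline M_s$ is the *reduction* of $M$ at $s$. Two choices of $m$ give the same lattices once $T$ is large.

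**Main Theorem 1.** *Let $M_1,\dots,M_t$ be pairwise non-isomorphic simple $D_k$-modules of geometric origin. If $T$ is large enough, the following hold at every Witt point $s$.*

1. *Each $\overline M_{i,s}$ is a nonzero, absolutely simple $D_\kappa$-module. Its support is the reduction of the support of $M_i$.*
2. *The $\overline M_{i,s}$ are pairwise non-isomorphic.*
3. *Each $\overline M_{i,s}$ is a finitely generated unit $R_\kappa[F^e]$-module, for some $e$ independent of $s$.*
4. *If $s$ is injective, the only $D_V$-submodules of $M_{i,s}[1/p]$ are zero, the whole module, and the lattices $p^j\Lambda_s(M_i)$ with $j\in\mathbb Z$.*

For $k=\overline{\mathbb Q}$ this is a statement about all but finitely many primes of a number field. The slopes of Frobenius play no role in it. In particular, the reduction is nonzero even when the family has no unit-root cohomology.

**Main Theorem 2.** *Let $Y\subseteq X=\operatorname{Spec}R$ be as above. There are descent data $(R_T,I_T)$ over a finitely generated subring $T\subseteq k$ with the following property. Put $L=\mathcal L(Y,X)\cap H^c_{I_T}(R_T)$. At every closed point $z$ of $\operatorname{Spec}T$, the map*
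$$L\otimes_T\kappa(z)\longrightarrow H^c_{I_z}(R_z)$$
*is an isomorphism onto $\mathcal L(Y_z,X_z)$. If $k=\overline{\mathbb Q}$, one can also arrange that $L$ is generated over $D_{R_T/T}$ by any given nonzero element of $\mathcal L(Y,X)$.*

This answers Question 1.1. Models have to be taken inside $\mathcal L(Y,X)$, because a finite presentation introduces torsion. Already $D/D\partial$ on the affine line has a non-simple reduction.

### 1.1. Earlier work

The reduction of the ring $D_R$ was studied in [SVdB], and the $p$-torsion of local cohomology in [BBLSZ]. The comparison of test and multiplier modules [Har, MeS] identifies the *image* in $H^c_{I_z}(R_z)$ of a finitely generated model of $\mathcal L(Y,X)$, but says nothing about the kernel. The quotient $H^c_I(R)/\mathcal L(Y,X)$ is compared across characteristics in [Bi1, ST, DW]. There one direction depends on ordinarity, in general on the weak ordinarity conjecture [MuS]. We neither use nor prove that conjecture.

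Tsuzuki [Ts] and D'Addezio [DA] proved that an irreducible overconvergent $F$-isocrystal is determined by its part of minimal slope. Their results have $p$ inverted. Parts (1) and (2) of Main Theorem 1 are an analogue modulo $p$ which also holds across the singular locus.

Several ingredients below have a history. The operator $\psi$ of Section 4 is Dwork's, and its contraction of degrees was used modulo $p$ by Anderson [An] and Bøgvad [Bø]. Proposition 3.3 follows the change-of-lift argument of Kedlaya and Tuitman [KT]. Lemma 2.3 is a form of Bitoun's purity theorem [Bi2]. Lemma 5.1 is a form of the Dwork–Robba theorem that bounded solutions exist.

### 1.2. Outline

Section 2 collects generalities. The density theorem shows that elements of bounded degree generate only the obvious submodules, in every fibre. The task is therefore to move an arbitrary submodule of the reduction into bounded degree.

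In Section 3 we embed $M$ in an explicit module of fractions which carries a $p$-adic Frobenius structure. Section 4 is the main step. It shows that this structure preserves the minimal extension, with bounds independent of $p$. In Section 5 we rescale it to a unit structure modulo $p$. Repeated Frobenius descent then lowers degrees, and Main Theorem 1 follows. Section 6 proves Main Theorem 2. Section 7 shows that the hypothesis of geometric origin cannot be dropped.

## 2. Notation and generalities

We enlarge $T$ finitely many times. A condition "$p\gg0$" is met by inverting an integer in $T$. The letter $C$ denotes a positive integer which may change from line to line. It depends only on the data over $T$, never on $s$ or $p$, and it remains valid when $T$ is enlarged.

For a $T$-module $N_T$ we write $N_s=N_T\otimes_TV$. A hat denotes $p$-adic completion. With $\sigma$ the Frobenius of $V$, we put $s'=\sigma s$ and $s^{(e)}=\sigma^es$. The ring $\widehat A_V$ is noetherian, and submodules of its finitely generated modules are closed.

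The Bernstein filtrations of $A_K$ and $D_K$, by the degree $|a|+|b|$, are written $B_j$. We use the same symbol for the filtration induced on a module with given generators.

### 2.1. Frobenius descent

Let $\phi$ be the $K$-algebra map $x_i\mapsto x_i^p$ of $R_K$. For an $R_K$-module $N$,
$$\phi^{e*}N=\bigoplus_{a\in[0,p^e)^n}x^a\otimes N .$$
We call the $u_a$ the *components* of $\sum x^a\otimes u_a$. If $N$ is an $A_K$-module, then so is $\phi^*N$, with $\partial_i(1\otimes u)=px_i^{p-1}\otimes\partial_iu$. If $N$ is a $D_K$-module, then so is $\phi^*N$, with
$$\sum_l z^l\,\partial_i^{[l]}(1\otimes u)=\sum_j\big((x_i+z)^p-x_i^p\big)^j\otimes\partial_i^{[j]}u.\tag{2.1}$$

Suppose $pK=0$. Then operators of order less than $p^e$ act on $\phi^{e*}N$ through the first factor, and $\partial_i^{[pj]}(1\otimes u)=1\otimes\partial_i^{[j]}u$. Moreover $A_K$ maps onto $\operatorname{End}_{\phi(R_K)}(R_K)$. Hence $N_1\mapsto\phi^{e*}N_1$ is a bijection between the $D_K$-submodules of $N$ and those of $\phi^{e*}N$. The submodule of $\phi^{e*}N$ generated by a set corresponds to the submodule of $N$ generated by its components. This is Frobenius descent ([Be], [Bl, §3.2]).

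**Lemma 2.1.** *Let $N$ be a $p$-torsion-free $A_V$-module, so that $D_V$ acts on $\phi^{e*}N[1/p]$.*

(a) *Any given operator in $D_V$ preserves $\phi^{e*}N$ once $e$ is large, independently of $N$.*

(b) *The operator $\partial_i^{[p]}$ preserves $\phi^*N$, and $\partial_i^{[p]}(1\otimes u)\equiv1\otimes\partial_iu \pmod p$.*

*Proof.* We have $\partial_i^l(y\otimes u)\equiv\partial_i^l(y)\otimes u$ modulo $p^e\phi^{e*}N$. So $\partial_i^{[l]}$ preserves $\phi^{e*}N$ when $e\ge v_p(l!)$. This gives (a).

For $l\le p$, the coefficient of $z^l$ in $((x_i+z)^p-x_i^p)^j$ is divisible by $p^j$, except that it equals $1$ for $(j,l)=(1,p)$. Since $p^j/j!\in p\mathbb Z_p$ for $j\ge1$, part (b) follows from (2.1) and the Leibniz rule. ∎

### 2.2. Multiplicities and models

A finitely generated $A_\kappa$-module $N$ of dimension at most $n$ has the multiplicity
$$\operatorname{mult}N=\lim_j\ n!\,j^{-n}\dim_\kappa B_jN .$$
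It is additive in exact sequences, and it is positive exactly when $N$ has dimension $n$. We also use a theorem of Bavula [Ba], see also [Ly]: *a finitely generated $D_\kappa$-module with $\dim_\kappa B_jN=O(j^n)$ has finite length.*

Let $M_\alpha=A_km_\alpha$ be finitely many pairwise non-isomorphic simple modules. By generic freeness we may assume that all graded pieces of the $M_{\alpha,T}=A_Tm_\alpha$ are $T$-free. For integers $\mu_\alpha\ge1$ put
$$S_T=\bigoplus_\alpha M_{\alpha,T}\otimes_TT^{\mu_\alpha}.\tag{2.2}$$

**Lemma 2.2.** *Fix $j$. After enlarging $T$, the following holds for every $T$-algebra $K$. A subset of $B_jS_T\otimes K$ generates an $A_K$-submodule of the form $\bigoplus_\alpha M_{\alpha,T}\otimes_TU_\alpha$. Here $U_\alpha\subseteq K^{\mu_\alpha}$ is spanned by the coordinates of its elements in a basis of $B_jM_{\alpha,T}$.*

*Proof.* By Quillen's lemma [Bj], $\operatorname{End}(M_\alpha)=k$. For each basis vector of $B_jM_{\alpha,T}$, the Jacobson density theorem therefore gives an operator in $A_k$ which sends it to $m_\alpha$ and kills all other basis vectors of all the $B_jM_{\beta,T}$. Enlarge $T$ so that these finitely many operators lie in $A_T$. ∎

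**Lemma 2.3.** *Let $Q_T$ be a finitely generated $A_T$-module. After enlarging $T$, for every map from $T$ to a field $\kappa$ of characteristic $p$, each nonzero submodule of $Q_T\otimes\kappa$ has dimension at least $n$.*

*Proof.* The Weyl algebra over a field of characteristic zero has global dimension $n$ [Bj]. After localizing $T$, the module $Q_T$ is $T$-free and has a projective resolution of length $n$. So $Q_T\otimes\kappa$ has projective dimension at most $n$ over $A_\kappa$.

The ring $A_\kappa$ is free of finite rank over its centre $\kappa[x^p,\partial^p]$, a polynomial ring in $2n$ variables. By the Auslander–Buchsbaum formula, all associated primes of $Q_T\otimes\kappa$ over the centre have height at most $n$. ∎

## 3. Modules of geometric origin

Modules with different supports will have reductions with different supports. It therefore suffices to prove Main Theorem 1 for modules with a common support $Y$, of dimension $d=n-c$ and with ideal $I$. In this section we place them in one explicit module and record the estimates we need.

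### 3.1. The ambient module

Shrink $U$ and take a disjoint union of families, multiplying by projective spaces if necessary. We may then assume that all the $M_i$ come from one family $Z\to U$ of pure relative dimension $w$.

After renumbering the coordinates and shrinking again, $U$ is finite étale over $U_0=\{g_0\ne0\}\subseteq\mathbb A^d$, with $g_0\in k[x_1,\dots,x_d]$. We may also assume that $E=H^*_{dR}(Z/U_0)$ is free, with a fixed basis of $r$ elements.

Choose $f_1,\dots,f_c\in I$ and a multiple $g\notin I$ of $g_0$ such that $IR_g=(f_1,\dots,f_c)$ and $Y_g=Y\cap\{g\ne0\}$ lies in $U$. Put $h=gf_1\cdots f_c$ and
$$H=E\otimes_{k[x_1,\dots,x_d]}H^c_I(R_g)=R_h^{\,r}\Big/\sum_iR_{h/f_i}^{\,r}.$$

This is the direct image of the pullback of $E$ to $Y_g$. That pullback is semisimple by Deligne's theorem [De, 4.2.6], and it has $H^*_{dR}(Z/U)|_{Y_g}$ as a quotient. So the socle $S$ of $H$ is a direct sum of minimal extensions with support $Y$, and all the $M_i$ occur among them. The quotient $H/S$ is $g$-power torsion.

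We give $S$ the model (2.2). Let $\Sigma\subseteq S_T$ be the finite generating set formed by the copies of the $m_\alpha$.

Spread these data out over $T$. We arrange that $h$ has a unit coefficient, that the $f_i$ form a regular sequence in $R_{T,g}$, and that $R_{T,g}/(f)$ is $T$-free with smooth, geometrically integral fibres. Then $H_T$ is $T$-free, since it is filtered by copies of this ring. We also arrange that each $m\in\Sigma$ is nonzero in every fibre of $H_T$.

### 3.2. Pole order and denominators

Put
$$G_j(h)=\{\,y/h^j:\ \deg y\le j(1+\deg h)\,\},$$
rounding real indices down. This filtration is multiplicative, and $G_j(h_1)\subseteq G_j(h)$ when $h_1$ divides $h$. We write $G_j$ for $G_j(h)^r$, and also for its image in $H_T$ or $H_s$.

The modules $H$ and $E\otimes R_h$ underlie mixed Hodge modules, so their $V$-filtrations are indexed by $\mathbb Q$ [Sa]. Thus every element $u$ of either module and every polynomial $y$ satisfy a Bernstein equation
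$$b(z)\,y^zu=\delta(z)\,y^{z+1}u,\qquad\delta(z)\in A_k[z],$$
in which $b\ne0$ has only rational roots. For trivial $E$ this goes back to Kashiwara [Kas]. We write each $b$ as a product of linear factors with integer coefficients.

Take these equations for $y=h$ and the basis vectors of $E$. Choose $j_0$ so that no integer less than $-j_0$ is a root, and put
$$H^\circ_T=A_TG_{j_0}\subseteq H_T .$$
Then $H^\circ_T\otimes\mathbb Q=H_T\otimes\mathbb Q$. After enlarging $T$ we have $S_T\subseteq H_T^\circ$, and $Q_T=H^\circ_T/S_T$ is $T$-free and satisfies Lemma 2.3. In particular, $S_s\subseteq H^\circ_s\subseteq H_s$ at every Witt point.

**Lemma 3.1.** *There are a constant $C_0$ and nonzero integers $n_j$, with $v_p(n_j)\le C_0j/p$ for all primes $p$, such that for $j\ge1$:*

(a) $n_jG_j\subseteq H^\circ_T$;

(b) $n_j\,g^{C_0j}G_j\subseteq S_T$;

(c) $n_jm\in A_T\,g^jm$ *for all* $m\in\Sigma$.

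*Proof.* Iterating the equations for $h$ gives
$$\prod_{j_0<l\le j}b(-l)\cdot G_j\subseteq B_{Cj}A_T\cdot G_{j_0}.$$
Each linear factor of $b$ takes distinct nonzero values of one sign and of size at most $Cj$. So the product divides $((Cj)!)^{\deg b}$, whose valuation is $O(j/p)$. This proves (a).

Some power $g^N$ maps $G_{j_0}$ into $S_T$, and $g^{N+i}B_iA_T\subseteq A_Tg^N$. This gives (b).

For (c), take the equation for $y=g$ and $u=m$, and choose $N$ larger than its roots. Since $m$ generates a simple module and $g^Nm\ne0$, we may assume $m\in A_Tg^Nm$. Now iterate from $N$ to $j$ as before.

Take $n_j$ to be the product of all the integers obtained. ∎

Fix a Witt point $s$. Write $h$ and $h'$ for the images of $h$ under $s$ and $s'$, and similarly for $g$. Then
$$\phi(h')=h^p+p\Delta,\qquad \deg\Delta\le p\deg h .$$
So $\phi$ identifies $\phi^*\widehat{R_{h'}}$ with $\widehat{R_h}$. Since $h$ is nonzero modulo $p$, inside $\widehat{R_h}$ we have
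$$G_j(h)\cap p^l\widehat{R_h}=p^lG_j(h).\tag{3.1}$$
Sums over $i\ge0$ below denote sets of convergent series.

**Lemma 3.2.** *We have $\phi(G_j(h'))\subseteq\sum_ip^iG_{p(i+j)}(h)$. The components of an element of $G_j(h)$ lie in $\sum_ip^iG_{\lceil j/p\rceil+i}(h')$.*

*Proof.* For the first claim, expand $(h^p+p\Delta)^{-j}$. For the second, put $l=\lceil j/p\rceil$ and write the element as
$$\frac y{h^{pl}}=\sum_i\binom{l+i-1}{i}\frac{p^i\,y\Delta^i}{\phi(h')^{l+i}},\qquad \deg y\le pl(1+\deg h).$$
The components of $y\Delta^i$ have degree at most $(l+i)(1+\deg h)$. ∎

### 3.3. The Frobenius matrix

**Proposition 3.3.** *After enlarging $T$, at each Witt point there are horizontal maps*
$$\Phi:\phi^*\widehat E_{s'}\to\widehat E_s,\qquad\Psi:\widehat E_s\to\phi^*\widehat E_{s'},\qquad \Phi\Psi=p^w,\quad\Psi\Phi=p^w .$$
*For every $l\ge1$, their matrix entries are congruent modulo $p^l$ to elements of $G_{Cpl}(g_0)$.*

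*Proof.* Let $\Phi$ be the Frobenius of relative crystalline cohomology [BO], and let $\Psi$ be its adjoint for Poincaré duality. Since $\Phi$ multiplies the pairing by $p^w$, the two identities hold. The Gram matrix and its inverse are fixed over $T$. So by Lemma 3.2 it suffices to bound $\Phi$. We regard $\Phi$ as a semilinear map for the Frobenius lift $\tau=\phi\sigma$, which extends to $\mathbb P^d_V$.

Consider one component of $\mathbb P^d\setminus U_0$. By resolution of singularities and generic smoothness, its generic point has an affine neighbourhood $U_1$ with two properties:

- there are étale coordinates $t_1,\dots,t_d$ on $U_1$ with $U_1\setminus U_0=\{t_1=0\}$;
- the family $Z$ extends to a projective log smooth family over $U_1$.

Spread this out so that the log de Rham cohomology $E_1$ is $T$-flat. It is a coherent extension of $E$ with a logarithmic connection. Its image in $E$ agrees with the span of our basis up to fixed powers of $t_1$.

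Let $\tau_1$ be the Frobenius lift $t_i\mapsto t_i^p$. By comparison with log crystalline cohomology [Kato, Theorem 6.4], the $\tau_1$-semilinear Frobenius $\Phi_1$ preserves $\widehat E_{1,s}$. For a basis vector $v$, Taylor's formula gives
$$\Phi(v)=\sum_{b}\frac{(\tau(t)-t^p)^b}{b!}\,\Phi_1\big(\nabla_{\partial/\partial t}^b\,v\big).$$
For $p>2$, the first factor is regular on $\widehat U_1$ and has valuation at least $|b|/2$. The second has a pole of order at most $p(C+|b|)$ along $t_1=0$. So modulo $p^l$ the entries of $\Phi$ have poles of order at most $Cpl$ there.

We may assume that $U_0$ and the finitely many sets $U_1$ cover every fibre of $\mathbb P^d_T$ up to codimension two. Since $\mathbb P^d_{V/p^l}$ is Cohen–Macaulay, the entries extend to global sections with poles of order at most $Cpl$ along $g_0=0$ and at infinity. These sections are the reductions of elements of $G_{Cpl}(g_0)$. ∎

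Tensoring with $\widehat{R_h}$ gives $A_V$-linear maps $\Phi$ and $\Psi$ between $\phi^*\widehat{R_{h'}}^{\,r}$ and $\widehat{R_h}^{\,r}$. The same holds with $h/f_i$ in place of $h$. So they descend to maps between $\phi^*\widehat H_{s'}$ and $\widehat H_s$. These maps are injective, because their composites are $p^w$.

## 4. Frobenius and the minimal extension

The completion $\widehat H$ is too coarse for our purpose, since $H_s/(H_s\cap S_s[1/p])$ can be $p$-divisible. We first lift $\Psi$ to the finer completion $\widehat H^\circ$. Then we show that the lift preserves $S$.

### 4.1. The operators $\psi_a$

Call an element of $\widehat{R_{h'}}^{\,r}$ *moderate* if it can be written as $\sum p^iu_i$ with $u_i\in G_{j+pi/2C_0}$ for some $j$. The moderate elements form an $A_V$-module. By Lemma 3.1(a), the image of such a series converges in $\widehat H^\circ_{s'}[1/p]$.

The limit depends only on the element. Indeed, if the series sums to zero, then by (3.1) the sum of its first $l$ terms lies in $p^lG_{j+pl/2C_0}$, and the image of this set tends to zero. We obtain an $A_V$-linear map from the moderate elements to $\widehat H^\circ_{s'}[1/p]$.

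By Lemma 3.2 and Proposition 3.3, the components of $\Psi(u)$ for $u\in G_j$ lie in
$$\sum_ip^i\,G_{j/p+C(i+1)}.\tag{4.1}$$
For $p\gg0$ they are moderate. If $u\in R^{\,r}_{h/f_\nu}$, the same computation with $h/f_\nu$ gives moderate series whose terms vanish in $H_{s'}$. Thus $\Psi$ lifts to an $A_V$-linear map
$$\Psi^\circ:H_s\longrightarrow\phi^*\widehat H^\circ_{s'}[1/p],\qquad\Psi^\circ(u)=\sum_ax^a\otimes\psi_a(u).$$

For $j=p\gg0$, Lemma 3.1(a) puts the $i$-th term of (4.1) in $p^{\lceil i/2\rceil}H^\circ_{s'}$. Hence
$$\psi_a(G_p)\subseteq\widehat H^\circ_{s'},\qquad \psi_a(G_p)\subseteq G_{Cl}+p^l\widehat H^\circ_{s'}\quad(l\ge1).\tag{4.2}$$

Let $P\subseteq\widehat H^\circ_{s'}$ be the $\widehat A_V$-submodule generated by the $\psi_a(m)$ with $m\in\Sigma$. Since $\phi^*P$ is stable under $A_V$, we have $\psi_a(S_s)\subseteq P$ for all $a$.

### 4.2. Stability of the socle

**Proposition 4.1.** *There are integers $b$ and $J$, independent of $s$, such that for $p\gg0$*
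$$p^b\widehat S_{s'}\subseteq P\subseteq\widehat S_{s'}\qquad\text{and}\qquad\psi_a(B_JS_s)\subseteq B_JS_{s'}+p^{b+1}\widehat S_{s'} .$$

*Proof.* **Step 1: approximating the generators.** We claim that for $m\in\Sigma$ and every positive multiple $l$ of $4$,
$$m\in p^{-Cl}P+p^{\,l/4-w}\widehat H^\circ_{s'}.\tag{4.3}$$

Fix a lift $\tilde m\in R^{\,r}_{T,h}$ of $m$. By Lemma 3.2 and Proposition 3.3, $\Phi(1\otimes\tilde m)$ is congruent modulo $p^l$ to some $v\in G_{C_1pl}$, where $C_1$ is a constant. Put $N=(C_0C_1+1)l$.

Since $\phi(g')\equiv g^p \pmod p$, the binomial expansion shows that $\phi(g')^N$ is congruent modulo $p^l$ to a polynomial $y$ which is divisible by $g^{p(N-l)}$ and has degree at most $pN\deg g$. Let $u=yv\in G_{Cpl}$.

By Lemma 3.1(b), the image of $u$ lies in $S_s[1/p]$. By Lemma 3.1(a), the image of $p^{Cl}u$ lies in $H^\circ_s\cap S_s[1/p]=S_s$. Hence
$$\psi_0(u)\in p^{-Cl}P.$$

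On the other hand, $u\equiv\Phi(1\otimes g'^N\tilde m)$ modulo $p^l$. So $\Psi(u)\equiv p^w\otimes g'^N\tilde m$ modulo $p^l$. By (4.1), the zeroth component of the difference lies in $\sum_ip^iG_{C(l+i)}$. It is divisible by $p^l$, so by (3.1) it lies in $\sum_{i\ge l}p^iG_{2Ci}$. For $p\gg0$, with a bound independent of $l$, Lemma 3.1(a) now gives
$$p^wg'^Nm\in\psi_0(u)+p^{l/2}\widehat H^\circ_{s'} .$$
Finally, $p^{l/4}m\in A_Vg'^Nm$ by Lemma 3.1(c), because $C_0N/p\le l/4$ for $p\gg0$. This proves (4.3).

Let $P^{\rm sat}=P[1/p]\cap\widehat H^\circ_{s'}$. It is closed, so letting $l\to\infty$ in (4.3) gives
$$\widehat S_{s'}\subseteq P^{\rm sat}.$$

**Step 2: counting multiplicities.** Filter $\overline P=P/pP$ by means of the generators $\psi_a(m)$. Choose $\pi_a\in A_V$ with
$$\pi_a\Psi^\circ(m)\equiv1\otimes\psi_a(m)\pmod{p\phi^*P}.$$
This is possible because $A_\kappa$ acts on $\phi^*\overline P$ through $\operatorname{End}_{\phi(R_\kappa)}(R_\kappa)$ and maps onto that ring. By Lemma 2.1(b),
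$$x^{a'+p\nu}\prod_i\big(\partial_i^{[p]}\big)^{\lambda_i}\,\pi_a\Psi^\circ(m)\equiv x^{a'}\otimes x^\nu\partial^\lambda\psi_a(m)\pmod{p\phi^*P}.$$

For $a'\in[0,p)^n$, the operator on the left has degree at most $p(|\nu|+|\lambda|)+j_1$, where $j_1$ is independent of $\nu$ and $\lambda$. So $\bigoplus_{a'}x^{a'}\otimes B_j\overline P$ lies in the image of
$$\phi^*P\cap\Psi^\circ\big(B_{pj+j_1}S_s[1/p]\big).$$
This is a torsion-free $V$-module of rank at most $\dim_kB_{pj+j_1}S$. Therefore
$$p^n\dim_\kappa B_j\overline P\le\dim_kB_{pj+j_1}S .$$
Letting $j\to\infty$, we find
$$\operatorname{mult}\overline P\le\operatorname{mult}S=\operatorname{mult}(S_{s'}/p).$$

The module $P^{\rm sat}$ is finitely generated, hence commensurable with $P$. By additivity, commensurable lattices have reductions of equal multiplicity. It follows that $(P^{\rm sat}/\widehat S_{s'})/p$ has multiplicity zero.

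This module embeds in $Q_{s'}/p$, because $P^{\rm sat}$ is saturated. By Lemma 2.3 it is zero. Thus $P^{\rm sat}=\widehat S_{s'}$, and in particular $P\subseteq\widehat S_{s'}$.

**Step 3: the uniform bounds.** Take $l=4w+4$ in (4.3) and put $b=Cl$. Since $\widehat Q_{s'}$ is torsion-free, Step 2 gives $p^bm\in P+p^{b+1}\widehat S_{s'}$ for all $m\in\Sigma$. As $P$ is closed, this implies $p^b\widehat S_{s'}\subseteq P$.

Choose a $T$-linear retraction $\rho:H^\circ_T\to S_T$, which exists because $Q_T$ is free. Take $l=b+1$ in (4.2). After inverting an integer, the finitely generated module $G_{Cl}$ lies in $H^\circ_T$. Then $\rho(G_{Cl})\subseteq B_JS_T$ for some $J$. For $p\gg0$ we have $B_JS_s\subseteq G_p$. Applying $\rho$ to (4.2) gives the last assertion. ∎

## 5. Proof of Main Theorem 1

With $J$ fixed, enlarge $T$ so that Lemma 2.2 holds for $j=J+n$. Put $\Lambda_s=D_VS_s\subseteq S_s[1/p]$. Then
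$$\overline\Lambda_s=\Lambda_s/p\Lambda_s=\bigoplus_\alpha\overline M_{\alpha,s}\otimes\kappa^{\mu_\alpha}.$$
The $V$-module $B_jD_V\cdot\Sigma$ is free of rank $O(j^n)$. So $\overline\Lambda_s$ has finite length, by §2.2.

We write $\overline B_j$ for the image of $B_jS_s$ in $\overline\Lambda_s$. A submodule of $\overline\Lambda_s$ is called *standard* if it has the form $\bigoplus\overline M_{\alpha,s}\otimes U_\alpha$ with subspaces $U_\alpha\subseteq\kappa^{\mu_\alpha}$.

**Lemma 5.1.** *Each $\overline M_{\alpha,s}$ is nonzero and has support $Y_\kappa$.*

*Proof.* A power of $I_T$ kills $m=m_\alpha$, so the support lies in $Y_\kappa$. Suppose it is smaller. Then $ym=p\,\delta m$ for some $\delta\in D_V$ and some $y\in R_V$ which does not vanish identically on $Y_\kappa$.

Iterating $\Psi$ embeds $\widehat H_s$ into $N=\phi^{e*}\widehat H_{s^{(e)}}$. By Lemma 2.1(a), we can choose $e$ so that $\delta$ preserves $N$. The image of $m$ is nonzero, so it equals $p^jv$ with $v\in N\setminus pN$. Then $yv=p\,\delta v\in pN$.

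As an $R_\kappa$-module, $N/p$ is a direct sum of copies of $H^c_I(R_{\kappa,g})$. The element $y$ acts injectively on it, which is a contradiction. ∎

**Proposition 5.2.** *There is an isomorphism of $D_\kappa$-modules $\beta:\overline\Lambda_s\to\phi^*\overline\Lambda_{s'}$ such that all components of $\beta(\overline B_J)$ lie in $\overline B_J$.*

*Proof.* By Proposition 4.1, $P$ is generated by elements of $B_JS_{s'}$. Lemma 2.2 therefore gives
$$P=\bigoplus_\alpha\widehat M_{\alpha,s'}\otimes U_\alpha,\qquad p^bV^{\mu_\alpha}\subseteq U_\alpha\subseteq V^{\mu_\alpha}.$$
Choose $\gamma\in\prod_\alpha GL_{\mu_\alpha}(V[1/p])$ with $\gamma U_\alpha=V^{\mu_\alpha}$. Then $p^b\gamma$ is integral, and the $\gamma\psi_a(m)$ generate $\widehat S_{s'}$. Since $B_JS_{s'}$ is saturated in $\widehat S_{s'}$, we also have
$$\gamma\psi_a(B_JS_s)\subseteq B_JS_{s'}+p\widehat S_{s'} .$$

The map $\gamma\Psi^\circ$ induces an $A_V$-linear map $S_s\to\phi^*\widehat\Lambda_{s'}$. Its target is a torsion-free $D_V$-module, and $D_V\subseteq A_V[1/p]$. So it extends to a $D_V$-linear map on $\Lambda_s$. Let $\beta$ be the reduction of this extension.

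The components of $\beta(\Sigma)$ generate $\overline\Lambda_{s'}$, so $\beta$ is surjective by Frobenius descent. The module $\overline\Lambda_{s'}$ is the twist of $\overline\Lambda_s$ by an automorphism of $\kappa$, and $\phi^*$ preserves length. So source and target have the same finite length, and $\beta$ is bijective. ∎

Let $\beta_e:\overline\Lambda_s\to\phi^{e*}\overline\Lambda_{s^{(e)}}$ be the composite of these maps for $s,s',\dots,s^{(e-1)}$. For a submodule $N\subseteq\overline\Lambda_s$, define $N^{(e)}$ by $\beta_e(N)=\phi^{e*}N^{(e)}$. The assignment $N\mapsto N^{(e)}$ is an isomorphism of submodule lattices.

**Lemma 5.3.** *For every submodule $N\subseteq\overline\Lambda_s$, the submodule $N^{(e)}$ is standard for $e\gg0$.*

*Proof.* By induction, the components of $\beta_e(\overline B_J)$ lie in $\overline B_J$. Any $u\in\overline\Lambda_s$ is a sum $\sum_{m\in\Sigma}\delta_mm$ with $\delta_m\in B_jD_\kappa$ for some $j$.

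If $p^e>j$, then $\delta_m$ acts through the first factor of $\phi^{e*}\overline\Lambda_{s^{(e)}}$. It sends each basis monomial $x^a$ to a polynomial of degree less than $2p^e$ in each variable. So the components of $\beta_e(u)$ lie in $\overline B_{J+n}$.

Apply this to finitely many generators of $N$. For large $e$, the module $N^{(e)}$ is then generated by elements of $\overline B_{J+n}$. By Lemma 2.2 it is standard. ∎

*Proof of Main Theorem 1.* (1) By Lemma 5.3, a composition series of $\overline\Lambda_s$ becomes a chain of standard submodules for large $e$. Its length is therefore at most $\sum\mu_\alpha$. Since all $\overline M_{\alpha,s}$ are nonzero, they are all simple. Reduction commutes with the flat extensions $W(\kappa)\to W(\kappa_1)$, for $\kappa_1\supseteq\kappa$ perfect, so they are absolutely simple. Lemma 5.1 gives the support.

(2) Write $\overline\Lambda_s=\bigoplus N_i$ with $N_i$ simple. For each isomorphic pair $N_i\cong N_j$ with $i\ne j$, choose the graph $N_{ij}\subseteq N_i\oplus N_j$ of an isomorphism. For large $e$, all $N_i^{(e)}$ and $N_{ij}^{(e)}$ are standard and simple. So each lies in a single block $\overline M_{\alpha,s^{(e)}}\otimes\kappa^{\mu_\alpha}$.

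The module $N_{ij}^{(e)}$ projects nontrivially to both $N_i^{(e)}$ and $N_j^{(e)}$, so these two lie in the same block. Since the $N_i^{(e)}$ span all the blocks, there are at least as many isomorphism classes as blocks. This proves (2).

(3) We have $\phi^*\overline\Lambda_{s'}=F^*\overline\Lambda_s$, where $F$ is the absolute Frobenius. By Proposition 5.2, $F^*$ permutes the isomorphism classes of the $\overline M_{\alpha,s}$. Let $e$ be the factorial of their number. Then there are $D_\kappa$-linear isomorphisms $F^{e*}\overline M_{\alpha,s}\cong\overline M_{\alpha,s}$. By a result of Emerton and Kisin recalled in [Bl, §3.2], a unit module which is finitely generated over $D_\kappa$ is finitely generated over $R_\kappa[F^e]$.

(4) The module $M_i$ is absolutely simple, so $M_{i,s}[1/p]$ is simple when $s$ is injective. Write $\Lambda=\Lambda_s(M_i)$, and let $\Gamma$ be a nonzero proper $D_V$-submodule. There is a least integer $j$ with $p^j\Lambda\subseteq\Gamma$. If $\Gamma\neq p^j\Lambda$, then $\Gamma/p^j\Lambda$ meets the simple module $p^{j-1}\Lambda/p^j\Lambda$ nontrivially. Then $p^{j-1}\Lambda\subseteq\Gamma$, contradicting the choice of $j$. ∎

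## 6. The intersection homology $D$-module

We now deduce Main Theorem 2. Over a number field it follows at once. For general $T$, an additional flatness argument passes from Witt points to closed fibres.

*Proof of Main Theorem 2.* Embed $X$ in $\mathbb A^n$. The direct image of $D$-modules under a closed embedding of smooth $T$-schemes is exact, commutes with base change, and preserves torsion-freeness over $T$. It takes local cohomology to local cohomology. Over a field it is Kashiwara's equivalence; see [Haa] for characteristic $p$. So we may assume $X=\mathbb A^n$.

Run Sections 3–5 with $E$ the trivial connection of rank one, $w=0$, and identity Frobenius matrices. Then $H_T=H^c_I(R_T)_g$ and $S=\mathcal L(Y,X)$. Choose the generator $m$ of $S$ in $H^c_I(R_T)$. We assume that $T$ is smooth over $\mathbb Z$ and that $R_T/I_T$ and $R_T/(I_T,g)$ are $T$-flat.

The module $H^c_I(R_T)$ embeds in $H_T$, and the quotient embeds in $H^{c+1}_{(I,g)}(R_T)$. The latter has no $T$-torsion, since $(I,g,t)$ has grade at least $c+2$ for $0\ne t\in T$. Hence $L=S\cap H_T$.

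**Step 1: Witt points.** The map $\overline\Lambda_s\to H_T\otimes\kappa$ is nonzero on $m$. By Main Theorem 1 it is injective, with simple image $D_\kappa m\subseteq H^c_I(R_\kappa)$.

The module $H_T\otimes\kappa$ is simple over $D_{R_{\kappa,g}}$ by Kashiwara's equivalence, so any two of its nonzero $D_\kappa$-submodules meet. Thus $D_\kappa m$ is the unique simple submodule $\mathcal L(Y_\kappa,X_\kappa)$.

The injectivity also says that $\Lambda_s$ is saturated in $H_s$. If $k=\overline{\mathbb Q}$, the completions of $T$ are Witt points. So $L=D_Tm$, and the theorem follows in this case.

**Step 2: general $T$.** Put $N_T=R_T\cdot B_JS_T$. By generic freeness [HR, Lemma 8.1] we may assume that $H_T/N_T$ is $T$-flat. We may also assume that $B_JS_T$ is a direct summand of the free $T$-module $H_T$.

Let $K$ be one of the regular domains whose product is $T/pT$. Since $H_T/L$ is torsion-free, we have inclusions $D_Km\subseteq L\otimes K\subseteq H_K$.

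Lift the map from $T$ to the perfect closure of $\operatorname{Frac}K$ to a Witt point $s$. It is flat, and $L\otimes_TV$ is saturated in $H_s$, so $L\otimes_TV=\Lambda_s$ by Step 1. Therefore $(L\otimes K)/D_Km$ is $K$-torsion.

It now suffices to show that $H_K/D_Km$ is $K$-flat. For then $L\otimes K=D_Km$, and every fibre $L\otimes\kappa(z)$ embeds in $H_{\kappa(z)}$ with image $D_{\kappa(z)}m$. Step 1 identifies this image with $\mathcal L(Y_z,X_z)$.

Let $K'$ be $K$ regarded as a $T$-algebra through Frobenius. Let
$$\theta:H_K\to F^*H_K=\phi^*H_{K'}$$
be the canonical isomorphism. At any Witt point over $K$, it induces $\Psi$ modulo $p$. For an $R_K$-submodule $N$ write $F(N)=\theta^{-1}(F^*N)$.

The components of $\theta(B_JS_T\otimes K)$ lie in $B_JS_T\otimes K'$. This holds at the generic point by Proposition 4.1, and hence over $K$ because $B_JS_T$ is a direct summand. So $N_K\subseteq F(N_K)$. The increasing union $\bigcup_eF^e(N_K)$ is $D_K$-stable and contains $m$.

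Since $m$ is nonzero in every fibre, the coordinates of the components of $\theta(m)$ generate the unit ideal. By Lemma 2.2 these components generate $D_{K'}m$. Frobenius descent then gives $F(D_Km)=D_Km$. As $N_K\subseteq D_Km$, we conclude that
$$D_Km=\bigcup_eF^e(N_K),\qquad H_K/D_Km=\varinjlim_eF^{e*}(H_K/N_K).$$
Each term of the limit is $K$-flat, so the limit is too. ∎

## 7. Examples and counterexamples

**Example 7.1 (Where ordinarity enters).** Let $f$ be a smooth ternary cubic over $\overline{\mathbb Q}$. The quotient $H^1_{(f)}(R_T)/L$ is torsion-free and has length two in characteristic zero. By Main Theorem 2, its reduction is $H^1_{(f)}(R_z)/\mathcal L(Y_z,X_z)$. This has length one at ordinary primes and is zero at supersingular ones [Bl, Bi1]. The missing composition factors disappear because they are $p$-divisible. The submodule $L$ has a simple reduction in both cases.

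**Corollary 7.2.** *In the situation of Main Theorem 1, let $y_i\in V[[x]]$ be annihilated by $\operatorname{Ann}_{A_T}(m_i)$ and nonzero modulo $p$. Then the reductions of the $y_i$ generate pairwise non-isomorphic simple $D_\kappa$-modules. In particular, they are linearly independent over $\kappa(x)$.*

*Proof.* The assignment $m_i\mapsto y_i$ defines a nonzero map $\overline M_{i,s}\to\kappa[[x]]$. A sum of pairwise non-isomorphic simple submodules is direct. ∎

**Example 7.3 (A simple holonomic module with non-simple reductions).** Let $n=1$ and $\vartheta=x\partial$. The operator
$$\vartheta\left(\vartheta-\tfrac12\right)-x\left(\vartheta+\tfrac13\right)^3$$
defines a simple module on $\mathbb G_m$, since neither $0$ nor $\frac12$ is congruent to $-\frac13$ modulo $\mathbb Z$ [Katz, §3.2]. Let $M$ be its minimal extension to $\mathbb A^1$, generated by the class of a large power of $x$.

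For $\lambda=0$ and $\lambda=\frac12$, the operator has the formal solution
$$y_\lambda=x^\lambda\sum_{j\ge0}\frac{(\lambda+\frac13)_j^3}{(\lambda+1)_j(\lambda+\frac12)_j}\,x^j .$$
For $p\ge5$, each rising factorial here has valuation $j/(p-1)+O(\log j)$. So the coefficients tend to zero $p$-adically. After scaling, the two solutions define nonzero maps from $\overline M_s$ to $\kappa[x^{\pm1}]$ and to $x^{1/2}\kappa[x^{\pm1}]$.

If $\overline M_s$ were simple, it would embed in both. Every nonzero submodule of the first contains $1$, which is killed by all $\partial^{[l]}$ with $l\ge1$. The second contains no nonzero element with this property. So $\overline M_s$ is not simple for any large $p$.

### 7.1. Endomorphisms of simple modules

Quillen's lemma entered Lemma 2.2 in characteristic zero. Blickle asks in [Bl, §6.3] whether it holds in characteristic $p$. For algebras of finite type it does.

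**Proposition 7.4.** *Let $R$ be a finitely generated algebra over a field $\kappa$ of characteristic $p$. Every endomorphism $\xi$ of a simple $D_{R/\kappa}$-module $N$ is algebraic over $\kappa$.*

*Proof.* The ring $D_{R/\kappa}$ is the union of the rings $D^{(e)}=\operatorname{End}_{\kappa[R^{p^e}]}(R)$, each of which is a finite $R$-module. Fix $0\ne u\in N$, and let a variable $t$ act as $\xi$. Choose a maximal ideal $\mathfrak n$ of $R[t]$ containing $\operatorname{Ann}u$. By the Nullstellensatz, $\mathfrak n$ contains a nonzero $q\in\kappa[t]$.

Suppose $q(\xi)\ne0$. Then it is invertible, by Schur's lemma. For large $e$, both $\xi u$ and $q(\xi)^{-1}u$ lie in $N_e=D^{(e)}u$. So $N_e$ is a finite $R[t]$-module with $qN_e=N_e$. Nakayama's lemma gives $(N_e)_{\mathfrak n}=0$, contradicting $\operatorname{Ann}u\subseteq\mathfrak n$. ∎

## 8. Problems

The module of Example 7.3 is irregular. For regular connections with rational exponents, the main input our proof lacks is the Frobenius structure of Proposition 3.3.

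**Problem 8.1.** *Do parts (1), (2) and (4) of Main Theorem 1 hold for every irreducible connection over a number field whose solutions converge on the generic unit disc at almost all primes?*

The Bombieri–Dwork conjecture predicts that such connections are of geometric origin, and so predicts a positive answer.

For $\mathcal L(Y,X)$, the minimal root in characteristic $p$ is the parameter test module [Bl]. For large $p$ this is the reduction of the multiplier module [Har, MeS], which is the lowest step of the Hodge filtration.

**Problem 8.2.** *For a general $M$ of geometric origin, can the minimal root of $\overline M_s$ be described by the Hodge filtration of $M$?*
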